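\documentclass[11pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\frakM}{\mathfrak{M}}
\newcommand{\frakS}{\mathfrak{S}}
\newcommand{\frakJ}{\mathfrak{J}}
\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclarePairedDelimiter\norm{\lVert}{\rVert}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
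\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Incomplete Vinogradov systems in two variables]{Incomplete Vinogradov systems in two variables:\\ the main conjecture for every set of degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the sharp mean value estimate for Weyl sums in two variables whose phases consist of all monomials with degree in an arbitrary finite set.
These systems are in general not translation invariant.
We deduce the asymptotic formula for rational lines on an intersection of diagonal hypersurfaces of distinct degrees $k_1,\dots,k_n$ in more than $\sum_m k_m(k_m+1)$ variables, which is the square-root barrier.
\end{abstract}

\maketitle

\section{Introduction}

We start with the mean values to be studied.
Let $\calK=\{k_1>\dots>k_n\}$ be a non-empty set of positive integers, and put $k:=k_1$.
List all binary monomials with degree in $\calK$ in a vector
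\begin{equation}
\Phi(x,y):=\bigl(x^{\kappa-j}y^j\bigr)_{\kappa\in\calK,\ 0\le j\le\kappa}.
\end{equation}
The number of these monomials and the sum of their degrees are
\begin{equation}\label{eq:p}
R:=\sum_{\kappa\in\calK}(\kappa+1),\qquad p:=\sum_{\kappa\in\calK}\kappa(\kappa+1).
\end{equation}
The letter $p$ will always stand for this even integer.
For $s\ge1$ and $N\ge2$, let $J_{\calK,s}(N)$ be the number of solutions of
\begin{equation}\label{eq:system}
\Phi(z_1)+\dots+\Phi(z_s)=\Phi(z_{s+1})+\dots+\Phi(z_{2s})
\end{equation}
with $z_i\in\Z^2\cap[-N,N]^2$.
The diagonal solutions and the arc around the origin give $J_{\calK,s}(N)\gtrsim N^{2s}+N^{4s-p}$, see Section~\ref{sec:lower}.
The \emph{main conjecture} for \eqref{eq:system} is the reverse inequality up to $N^\epsilon$:
\begin{equation}\label{eq:conj}
J_{\calK,s}(N)\lesssim_\epsilon N^\epsilon\bigl(N^{2s}+N^{4s-p}\bigr).
\end{equation}
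Our aim is to prove \eqref{eq:conj} for all $\calK$ and all $s$.

\subsection{Previous results}
The system \eqref{eq:system} is translation invariant only for $\calK=\{1,\dots,k\}$, when it is the Parsell--Vinogradov system in two variables.
In that case \eqref{eq:conj} was proved by Bourgain and Demeter \cite{BD16} for $k=2$, by Bourgain, Demeter, and Guo \cite{BDG17} for $k=3$, and by Guo and Zhang \cite{GZ19} for all $k$.
Their work followed that of Parsell \cite{Par05} and of Parsell, Prendiville, and Wooley \cite{PPW13}.
Further translation invariant systems are treated in \cite{GZK20,GOZZ23}.

For other sets $\calK$ we call the system \emph{incomplete}.
The standard way to handle it is to restore the missing equations and to sum over their right-hand sides.
Together with \cite{GZ19}, this gives \eqref{eq:conj} for
\begin{equation}\label{eq:old-range}
2s\ge\tfrac13k(k+1)(k+2),
\end{equation}
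however small $\calK$ may be.
For the application to lines on a diagonal cubic hypersurface, Yeon \cite{Yeo26} and Parsell and Yeon \cite{PY26} recently improved on this approach, bringing the number of variables down from $21$ to $18$.

Few sharp estimates are known without translation invariance.
In one variable, the main conjecture holds for the complete system \cite{BDG16,Woo19}, while for general sets of degrees it is a well-known open problem, see \cite{BW17}.
The closest results to ours are due to Wooley, who recently proved the main conjecture for a subsystem of Vinogradov's system \cite{Woo26a} and for the two-variable systems $(hz^j)_{0\le j<k}$ and $(hz^j)_{1\le j\le k}$ \cite{Woo26b}.
The latter proofs pass to a larger translation invariant system.

If $\calK=\{k\}$, then \eqref{eq:conj} can also be deduced from decoupling for the cone over the moment curve, since distinct slopes $y/x$ are $N^{-2}$-separated.
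That argument stops at $2s=k(k+1)$ and gains nothing from further degrees.
Our main concern is therefore the case $n\ge2$, where we know of no incomplete system for which \eqref{eq:conj} had been established for all $s$.

\subsection{Mean values and lines}
We write $e(t)=e^{2\pi it}$.
Implicit constants may depend on $\calK$ and on the exponents, but not on $N$.

\begin{theorem}\label{thm:mean}
Let $\calK$ be any non-empty finite set of positive integers, and let $0<q<\infty$.
Then, for all $\epsilon>0$ and all coefficients with $\abs{c_z}\le1$,
\begin{equation}\label{eq:mean}
\int_{[0,1]^R}\abs[\Big]{\sum_{z\in\Z^2\cap[-N,N]^2}c_z\,e(\alpha\cdot\Phi(z))}^q\,d\alpha
\lesssim_\epsilon N^\epsilon\bigl(N^q+N^{2q-p}\bigr).
\end{equation}
In particular, \eqref{eq:conj} holds for every $s\ge1$.
\end{theorem}

The system \eqref{eq:system} arises when one counts lines.
Given non-zero integers $c_{\kappa,i}$, consider the variety
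\begin{equation}\label{eq:variety}
c_{\kappa,1}Z_1^\kappa+\dots+c_{\kappa,s}Z_s^\kappa=0\qquad(\kappa\in\calK).
\end{equation}
It contains the span of $\mathbf x,\mathbf y\in\Z^s$ precisely when
\begin{equation}\label{eq:lines}
\sum_{i=1}^sc_{\kappa,i}x_i^{\kappa-j}y_i^j=0\qquad(\kappa\in\calK,\ 0\le j\le\kappa).
\end{equation}

\begin{theorem}\label{thm:lines}
Let $k\ge2$ and $s>p$.
There are constants $C\ge0$ and $\eta>0$ such that the number of linearly independent pairs $\mathbf x,\mathbf y\in\Z^s\cap[-N,N]^s$ satisfying \eqref{eq:lines} is
\begin{equation}\label{eq:asymptotic}
CN^{2s-p}+O(N^{2s-p-\eta}).
\end{equation}
If \eqref{eq:lines} has a non-singular solution over every completion of $\Q$, then $C>0$.
\end{theorem}

For example, $k^2+k+3$ variables suffice for $\calK=\{1,k\}$, and $2k^2+1$ suffice for $\calK=\{k-1,k\}$.
In both cases \eqref{eq:old-range} requires about $k^3/3$.
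For every even $s$ with $4\le s<p$, there are coefficients for which \eqref{eq:asymptotic} is false.
We make no claim about incomplete systems in one variable, or in three or more variables.

\subsection{The main decoupling inequality}
We work over the $\ell$-adic numbers, for a large prime $\ell$.
If $\mu$ is a linear form in $(x,y)$ and $u$ is the quotient of an independent linear form by $\mu$, then the entries of $\Phi$ span the space
\begin{equation}
V:=\operatorname{span}_{\Q_\ell}\{\mu^\kappa u^j:\ \kappa\in\calK,\ 0\le j\le\kappa\}.
\end{equation}
We think of $\mu$ as a radius and of $u$ as a slope.
Let $\psi$ be a character of $\Q_\ell$ with kernel $\Z_\ell$.
Given a finite set $A\subset\Z_\ell^\times\times\Z_\ell$ of points $\xi=(\mu,u)$ and complex coefficients $c_\xi$, define
\begin{equation}
F_E(\alpha):=\sum_{\xi\in A\cap E}c_\xi\,\psi(\alpha(\xi)),\qquad\alpha\in V,
\end{equation}
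and $F:=F_A$.
Norms are taken with respect to the Haar probability measure on a compact open subgroup $\Omega\subset V$.
We always take $\Omega$ so large that it contains the finitely many compact subgroups used in the proof, and that $\norm{F_E}_p^p$ is the weighted number of solutions $\xi_1,\dots,\xi_p\in A\cap E$ of
\begin{equation}\label{eq:adic-system}
\sum_{i\le p/2}\alpha(\xi_i)=\sum_{i>p/2}\alpha(\xi_i)\qquad\text{for all }\alpha\in V.
\end{equation}
Let $\calP(a)$ be the partition of $\Z_\ell$ into balls of radius $\ell^{-a}$.
For $b\ge1$, let $\calP^\times(b)$ be the set of those balls in $\calP(b)$ that lie in $\Z_\ell^\times$.

\begin{theorem}\label{thm:dec}
For every $\epsilon>0$ and every prime $\ell$ that is large enough in terms of $\calK$ and $\epsilon$, there is a constant $C=C(\calK,\epsilon,\ell)$ such that, for all $A$, all $(c_\xi)$, and all integers $L\ge1$,
\begin{equation}\label{eq:dec}
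\norm{F}_p^2\le C\ell^{\epsilon L}
\max_{\substack{a\ge0,\ b\ge1\\ L\le a+b\le L+C}}\ \ell^b\sum_{U\in\calP(a)}\ \max_{M\in\calP^\times(b)}\norm{F_{M\times U}}_p^2.
\end{equation}
\end{theorem}

In words, there is square-root cancellation among rectangles of area about $\ell^{-L}$, but the shape of the rectangles depends on $F$.
This is enough for Theorem~\ref{thm:mean}, because rectangles of area $N^{-2}$ contain few integer points on average, whatever their shape.

\subsection{Novelty of the proof}
Let us see what goes wrong with the two obvious shapes when $\calK=\{1,3\}$, so that $p=14$.
Near a point, the surface $(\mu^\kappa u^j)$ is modelled on
\begin{equation}\label{eq:model}
(v,\,w,\,v^2,\,vw,\,w^2,\,w^3),
\end{equation}
where $v$ and $w$ are rescaled versions of $\mu$ and $u$.
The degrees in \eqref{eq:model} add up to $11$, so decoupling into squares loses a power beyond $L^{11}$.
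This surface also violates the Brascamp--Lieb transversality condition for second order tangent spaces, as does the example in \cite[Section 1.5]{GZK20}.
Decoupling in $u$ alone loses a power beyond $L^{12}$, see Example~\ref{ex:strips}.

Our strategy comes from the treatment of the surface $(r,s,t,r^2,s^2+rt)$ by Guo, Oh, Roos, Yung, and Zorin-Kranich \cite{GORYZ}.
They compensate for a lack of transversality by refining two groups of frequency variables in turn, at staggered scales.
The localization of one group produces a thin spatial slab on which the other group can be decoupled.
Their slab inequality concerns the surface $(r,t,r^2,rt)$, which forms the first four coordinates of \eqref{eq:model}.

We alternate between $\mu$ and $u$, and keep $\mu$ subdivided a fixed number $B$ of digits ahead of the current rectangle.
For a cone, such a localization of the radius is due to Pramanik and Seeger \cite{PS07}, see also \cite{BD15}.
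With several degrees, it is no longer enough to look at one piece of the subdivision, because the extra curvature only appears when $n$ separated values of $\mu$ contribute at the same point.
We therefore keep all pieces together in a square function.
A broad--narrow analysis in the manner of Bourgain and Guth \cite{BG11} then decides which variable moves next.
If $n$ values of $\mu$ contribute, we decouple in $u$ at the full exponent $p$ and leave $\mu$ alone.
If fewer contribute, we refine $\mu$, and the cost is exactly that of square-root cancellation.

The slab estimate for square functions, Theorem~\ref{thm:slab}, is proved by an entropy argument.
Its two inputs, $L^2$ orthogonality and a multilinear Kakeya type bound, are those of \cite{BD15,BDG16}.
The comparison of square functions at successive scales is in the spirit of \cite{GMW24}, the use of entropy for multilinear inequalities follows \cite{CC09}, and the $\ell$-adic setting is that of efficient congruencing \cite{Woo19}.
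The proof of Theorem~\ref{thm:mean} does not rely on any earlier decoupling or mean value theorem.

\section{A counting argument}\label{sec:count}

In this section we deduce Theorem~\ref{thm:mean} from Theorem~\ref{thm:dec}.
Let $\ell\equiv1\pmod4$ be a prime, and let $\iota\in\Z_\ell$ satisfy $\iota^2=-1$.
For $z=(x,y)$, put
\begin{equation}
\mu(z):=x+\iota y,\qquad\nu(z):=x-\iota y.
\end{equation}
The map $(\mu,\nu)$ is an automorphism of $\Z_\ell^2$, and $\mu(z)\nu(z)=\abs z^2$ for $z\in\Z^2$.
Let $A_N$ be the set of $z\in\Z^2\cap[-N,N]^2$ for which $\mu(z)$ is a unit.
We identify $A_N$ with a subset of $\Z_\ell^\times\times\Z_\ell$ through the injective map $z\mapsto(\mu(z),\nu(z)/\mu(z))$.

\begin{lemma}\label{lem:count}
If $a\ge0$, $b\ge1$, and $\ell^{a+b}\ge N^2$, then
\begin{equation}\label{eq:count}
\sum_{U\in\calP(a)}\ \max_{M\in\calP^\times(b)}\#\bigl(A_N\cap(M\times U)\bigr)^2\lesssim\ell^a\log N.
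\end{equation}
\end{lemma}

\begin{proof}
Let $U=u_0+\ell^a\Z_\ell$, and let $z$ be the difference of two points of $A_N\cap(M\times U)$.
Then $\abs z\le3N$ and
\begin{equation}\label{eq:difference}
\mu(z)\equiv0\pmod{\ell^b},\qquad\nu(z)\equiv u_0\mu(z)\pmod{\ell^a}.
\end{equation}

Case 1: $a\le b$.
By \eqref{eq:difference}, the integer $\abs z^2=\mu(z)\nu(z)$ is divisible by $\ell^{a+b}$.
Hence the points of $A_N\cap(M\times U)$ are $N$-separated, and there are $O(1)$ of them.

Case 2: $a>b$.
Put $t:=a-b$ and $Z:=3N\ell^{-b}$, so that $Z^2\le9\ell^t$.
By \eqref{eq:difference}, the vector $\ell^{-b}z$ has length at most $Z$ and lies in the lattice
\[
\Gamma(u_0):=\{z'\in\Z^2:\ \nu(z')\equiv u_0\mu(z')\pmod{\ell^t}\},
\]
which has index $\ell^t$.
Let $\lambda_1(u_0)\le\lambda_2(u_0)$ be its successive minima.
Since $\lambda_2(u_0)\gtrsim\ell^{t/2}\gtrsim Z$, we get
\[
\#\bigl(A_N\cap(M\times U)\bigr)\lesssim1+Z/\lambda_1(u_0).
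\]
Suppose that $\ell^g$ is the highest power of $\ell$ dividing a non-zero vector $z'$.
Then $z'\in\Gamma(u_0)$ for at most $\ell^g$ residues $u_0$ modulo $\ell^t$.
This is trivial for $g\ge t$.
For $g<t$, the congruence forces $\ell^{-g}\mu(z')$ to be a unit, and so it determines $u_0$ modulo $\ell^{t-g}$.
Therefore
\[
\sum_{u_0\bmod\ell^t}\Bigl(1+\frac Z{\lambda_1(u_0)}\Bigr)^2
\lesssim\ell^t+Z^2\sum_{g\ge0}\ell^g\sum_{\substack{z'\in\ell^g\Z^2\\0<\abs{z'}\le Z}}\abs{z'}^{-2}
\lesssim\ell^t\log N.
\]
Each residue modulo $\ell^t$ accounts for $\ell^b$ balls $U$, and \eqref{eq:count} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mean} assuming Theorem~\ref{thm:dec}]
By H\"older's inequality for $q<p$ and the trivial bound for $q>p$, it is enough to treat $q=p$.
Since $p$ is even, we may also take $c_z=1$.

Given $\epsilon$, fix a prime $\ell\equiv1\pmod4$ to which Theorem~\ref{thm:dec} applies.
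Every non-zero $z\in\Z^2\cap[-N,N]^2$ is a power of $\ell$ times a vector on which $\mu$ or $\nu$ is a unit.
Thus these $z$ split into $O(\log N)$ classes, each of which is mapped into $A_N$ by a dilation and possibly the reflection $y\mapsto-y$.
Both operations preserve \eqref{eq:system}.
By the triangle inequality, it suffices to show that \eqref{eq:system} with $2s=p$ has $O(N^{p+O(\epsilon)})$ solutions in $A_N$.

The forms $\mu^{\kappa-j}\nu^j=\mu^\kappa u^j$ with $0\le j\le\kappa$ are a basis of the binary forms of degree $\kappa$ over $\Q_\ell$.
So \eqref{eq:system} is equivalent to \eqref{eq:adic-system}, and the number of solutions is $\norm F_p^p$ with $A=A_N$ and $c_\xi=1$.
Apply Theorem~\ref{thm:dec} with the least $L$ such that $\ell^L\ge N^2$.
Bounding $\norm{F_{M\times U}}_p$ by the number of terms and using Lemma~\ref{lem:count}, we find
\[
\norm F_p^2\lesssim_\epsilon\ell^{\epsilon L}\ell^L\log N\lesssim_\epsilon N^{2+3\epsilon}.\qedhere
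\]
\end{proof}

\section{Decoupling for the surface $(\mu^\kappa u^j)$}\label{sec:dec}

This section contains the proof of Theorem~\ref{thm:dec}.
Fix $0<\epsilon<1$, and set
\begin{equation}\label{eq:parameters}
h_0:=\Bigl\lceil\frac{2n(k+1)+7}{\epsilon}\Bigr\rceil,\qquad h_1:=h_0k^{\lceil1/\epsilon\rceil},\qquad B:=kh_1.
\end{equation}
Let $\ell$ be a prime with
\begin{equation}\label{eq:ell}
\ell>k,\qquad\ell\ge3h_1,\qquad\ell^{2\epsilon}\ge12k^2.
\end{equation}

\begin{notation}
For a ball $U$, we write $\calP(U,h)$ for its partition into $\ell^h$ balls of equal radius.
The members of $\calP(U,1)$ are the \emph{children} of $U$.
For balls $M\subset\Z_\ell^\times$ and $U\subset\Z_\ell$, define
\begin{equation}
S_{M,U}:=\Bigl(\sum_{M'\in\calP(M,B)}\abs{F_{M'\times U}}^2\Bigr)^{1/2},\qquad
T_{M,U}:=\Bigl(\sum_{M'\in\calP(M,B-1)}\abs{F_{M'\times U}}^2\Bigr)^{1/2}.
\end{equation}
Then
\begin{equation}\label{eq:ST}
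S_{M,U}^2=\sum_{X\in\calP(M,1)}T_{X,U}^2,\qquad T_{X,U}\le\sum_{Y\in\calP(U,1)}T_{X,Y}.
\end{equation}
A \emph{transverse collection} in $M\times U$ is a set of pairs
\[
\calC=\{(X_m,Y_{m,i}):\ 1\le m\le n,\ 0\le i\le k\},
\]
where $X_1,\dots,X_n$ are distinct children of $M$ and, for each $m$, the balls $Y_{m,0},\dots,Y_{m,k}$ are distinct children of $U$.
\end{notation}

We will alternate between the next two propositions.
The first refines $\mu$, and the second refines $u$.

\begin{proposition}\label{prop:mu}
For all balls $M\subset\Z_\ell^\times$ and $U\subset\Z_\ell$,
\begin{equation}
\norm[\Big]{\max_{X\in\calP(M,1)}T_{X,U}}_p^2\le\ell\max_{X\in\calP(M,1)}\norm{S_{X,U}}_p^2.
\end{equation}
\end{proposition}

\begin{proposition}\label{prop:u}
For all balls $M\subset\Z_\ell^\times$ and $U\subset\Z_\ell$, and every transverse collection $\calC$ in $M\times U$,
\begin{equation}\label{eq:prop-u}
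\norm[\Big]{\min_{(X,Y)\in\calC}T_{X,Y}}_p^2\le\sum_{h=h_0}^{h_1}\ell^{\epsilon h}\sum_{U'\in\calP(U,h)}\norm{S_{M,U'}}_p^2.
\end{equation}
\end{proposition}

The ball $M$ on the right-hand side of \eqref{eq:prop-u} is the one we started with.
This is why the subdivision of $\mu$ does not have to be paid for again at each step.

\begin{proof}[Proof of Theorem~\ref{thm:dec} assuming Propositions~\ref{prop:mu} and~\ref{prop:u}]
Fix $M$ and $U$, and write $S:=S_{M,U}$.
Let $X$ and $Y$ run through the children of $M$ and $U$, respectively.
We claim that, pointwise,
\begin{equation}\label{eq:BG}
S^2\le4k^2\sum_YS_{M,Y}^2+2n\max_XT_{X,U}^2+\ell^6\sum_{\calC}\min_{(X,Y)\in\calC}T_{X,Y}^2,
\end{equation}
where $\calC$ runs through the transverse collections, of which there are at most $\ell^{2n(k+1)}$.

At a given point, call $X$ \emph{rich} if $T_{X,Y}\ge\ell^{-3}S$ for at least $k+1$ choices of $Y$.
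If there are $n$ rich balls, then the last term of \eqref{eq:BG} is at least $S^2$.
Otherwise, the rich balls contribute at most $n\max_XT_{X,U}^2$ to the first sum in \eqref{eq:ST}.
Any other $X$ satisfies $T_{X,U}\le k\max_YT_{X,Y}+\ell^{-2}S$, and hence
\[
T_{X,U}^2\le2k^2\sum_YT_{X,Y}^2+2\ell^{-4}S^2.
\]
Summing over $X$ and absorbing the term $2\ell^{-3}S^2\le S^2/2$, we obtain \eqref{eq:BG}.

Now put
\[
\calD(a,b):=\sum_{U\in\calP(a)}\ \max_{M\in\calP^\times(b)}\norm{S_{M,U}}_p^2.
\]
Take $L^{p/2}$ norms in \eqref{eq:BG} and apply the two propositions.
After taking the maximum over $M$ and summing over $U$, this gives
\[
\calD(a,b)\le4k^2\calD(a+1,b)+2n\ell\,\calD(a,b+1)+\ell^{2n(k+1)+6}\sum_{h=h_0}^{h_1}\ell^{\epsilon h}\calD(a+h,b).
\]
By \eqref{eq:parameters}, \eqref{eq:ell}, and $n\le k$, the quantity $\widetilde\calD(a,b):=\ell^{b+2\epsilon(a+b)}\calD(a,b)$ therefore satisfies
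\[
\widetilde\calD(a,b)\le\frac13\widetilde\calD(a+1,b)+\frac13\widetilde\calD(a,b+1)+\frac1{3h_1}\sum_{h=h_0}^{h_1}\widetilde\calD(a+h,b).
\]
The coefficients add up to at most $1$.
So from any $(a,b)$ we can move, without decreasing $\widetilde\calD$, to a pair whose sum is larger by at least $1$ and at most $h_1$.
Starting at $(0,1)$, we reach a pair with $L\le a+b\le L+h_1$ and $\widetilde\calD(0,1)\le\widetilde\calD(a,b)$.

Finally, the Cauchy--Schwarz and Minkowski inequalities give
\[
\norm F_p^2\le\ell^{B+2}\calD(0,1),\qquad
\calD(a,b)\le\ell^B\sum_{U\in\calP(a)}\ \max_{M\in\calP^\times(b+B)}\norm{F_{M\times U}}_p^2.
\]
This proves \eqref{eq:dec} with $2\epsilon$ in place of $\epsilon$.
\end{proof}

\subsection{Flat decoupling and proof of Proposition~\ref{prop:mu}}
The argument is the usual flat decoupling inequality, applied to a square function.

\begin{proof}[Proof of Proposition~\ref{prop:mu}]
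Let $X$ be a child of $M$.
Let $\ell^{-b}$ be the radius of the balls in $\calP(X,B)$, and put $\gamma:=\ell^{-b}\mu^k\in V$.
The function $\gamma$ is constant modulo $\Z_\ell$ on each of these balls.
Since $k\mu^{k-1}$ is a unit, it takes different values modulo $\Z_\ell$ on different children of any ball in $\calP(X,B-1)$.
Hence $S_{X,U}(\alpha+t\gamma)$ does not depend on $t\in\Z_\ell$, and orthogonality of characters gives
\[
\int_{\Z_\ell}T_{X,U}(\alpha+t\gamma)^2\,dt=S_{X,U}(\alpha)^2.
\]
We also have $T_{X,U}^2\le\ell S_{X,U}^2$ pointwise.
It follows that
\[
\int_{\Z_\ell}T_{X,U}(\alpha+t\gamma)^p\,dt\le\ell^{p/2-1}S_{X,U}(\alpha)^p.
\]
Integrate in $\alpha$ and sum over the $\ell$ children $X$.
\end{proof}

\subsection{Decoupling on thin slabs and proof of Proposition~\ref{prop:u}}\label{sec:slab}
We first rescale.
Let $M=\mu_0+\ell^b\Z_\ell$ with $b\ge1$, let $U=u_0+\ell^a\Z_\ell$, and introduce the coordinates
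\[
v:=\ell^{-b}(\mu-\mu_0),\qquad w:=\ell^{-a}(u-u_0).
\]
Then $M\times U$ becomes $\Z_\ell^2$.
We identify the children of $M$ and of $U$ with elements of $\F_\ell$.
For $0\le j\le k$, put
\begin{equation}
n_j:=\#\{m:k_m\ge j\},\qquad
W_j:=\Z_\ell[v]\cap\operatorname{span}_{\Q_\ell}\{\mu^\kappa:\ \kappa\in\calK,\ \kappa\ge j\}.
\end{equation}
The modules $W_j$ decrease with $j$, and the polynomials in $w^jW_j$, $0\le j\le k$, span $V$.
Moreover,
\begin{equation}\label{eq:weight}
\sum_{j=1}^kjn_j=\sum_{m=1}^n\sum_{r=1}^{k_m}r=\frac p2.
\end{equation}

\begin{lemma}\label{lem:W}
The module $W_j$ has a basis $\omega_0,\dots,\omega_{n_j-1}$ with $\omega_i\equiv v^i\pmod\ell$.
\end{lemma}

\begin{proof}
Consider the first $n_j$ Taylor coefficients $\binom\kappa i\mu_0^{\kappa-i}$ of the polynomials $(\mu_0+\zeta)^\kappa$ with $\kappa\in\calK$, $\kappa\ge j$.
Their determinant is a power of $\mu_0$, times the Vandermonde determinant of these $\kappa$, divided by $\prod_{i<n_j}i!$.
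This is a unit, because $\ell>k$.
So the span of these polynomials has a basis $g_i\in\zeta^i+\zeta^{n_j}\Z_\ell[\zeta]$, $0\le i<n_j$.
Put $\omega_i(v):=\ell^{-bi}g_i(\ell^bv)$, so that $\omega_i\in v^i+\ell v^{n_j}\Z_\ell[v]$.
The coordinates of a polynomial in this basis are its first $n_j$ coefficients, and so the $\omega_i$ generate $W_j$.
\end{proof}

For $0\le t\le B$, define the lattice
\begin{equation}\label{eq:Lambda-t}
\Lambda_t:=\ell^{-B}W_0\oplus\bigoplus_{j=1}^k\ell^{-t}w^jW_j\subset V.
\end{equation}
It does not change if $w$ is replaced by $w-w_0$ with $w_0\in\Z_\ell$.
For a ball $\theta=w_0+\ell^h\Z_\ell$ with $kh\le B$, we fix the center $w_0$ and define
\begin{equation}\label{eq:Lambda-theta}
\Lambda(\theta):=\ell^{-B}W_0\oplus\bigoplus_{j=1}^k\ell^{-jh}(w-w_0)^jW_j.
\end{equation}
Then $\Lambda_0\subset\Lambda(\theta)\subset\Lambda_{kh}$, and by \eqref{eq:weight}
\begin{equation}\label{eq:index}
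[\Lambda(\theta):\Lambda_0]=\ell^{hp/2}.
\end{equation}

An element of $\ell^{-B}W_0$ is constant modulo $\Z_\ell$ on each ball of $\calP(M,B)$.
Translation by it multiplies each term $F_{M'\times\theta}$ of the square function $T_{X,\theta}$ by a unimodular number.
The other summands in \eqref{eq:Lambda-theta} take values in $\Z_\ell$ when $w\in\theta$.
Hence, for every child $X$ of $M$,
\begin{equation}\label{eq:loc-const}
T_{X,\theta}\text{ is invariant under translation by }\Lambda(\theta).
\end{equation}
In the same way, $T_{X,\theta}$ is invariant under $\Lambda_0$ for every ball $\theta\subset\Z_\ell$.

The cosets of $\Lambda_B$ are our slabs: on them the coefficient of $w^0$ plays no role.
Norms on a slab are taken with respect to its probability measure.

\begin{theorem}\label{thm:slab}
Let $\calC$ be a transverse collection and $\alpha_0\in V$.
Then there are an integer $h\in[h_0,h_1]$ and a pair $(X,Y)\in\calC$ such that
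\begin{equation}\label{eq:slab}
\norm[\Big]{\min_{(X',Y')\in\calC}T_{X',Y'}}_{L^p(\alpha_0+\Lambda_B)}^2
\le\ell^{\epsilon h}\sum_{\theta\in\calP(Y,h-1)}\norm{T_{X,\theta}}_{L^p(\alpha_0+\Lambda_B)}^2.
\end{equation}
\end{theorem}

\begin{proof}[Proof of Proposition~\ref{prop:u} assuming Theorem~\ref{thm:slab}]
Since $T_{X,\theta}\le S_{M,\theta}$, the right-hand side of \eqref{eq:slab} is at most
\[
\sum_{h=h_0}^{h_1}\ell^{\epsilon h}\sum_{U'\in\calP(U,h)}\norm{S_{M,U'}}_{L^p(\alpha_0+\Lambda_B)}^2.
\]
Take the $L^{p/2}$ norm in $\alpha_0\in\Omega$ and use the triangle inequality.
\end{proof}

\subsection{Proof of decoupling on thin slabs}
From here to the end of the section, logarithms and entropies are to base $\ell$.
The properties of entropy that we use are collected in Appendix~\ref{sec:entropy}.

Absorbing $\psi(\alpha_0(\xi))$ into $c_\xi$, we may assume $\alpha_0=0$.
All square functions below are then functions on the finite group $G:=\Lambda_B/\Lambda_0$.
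Let $g:=\min_{(X,Y)\in\calC}T_{X,Y}$, which we may assume is not identically zero.
Let $\beta$ be a random element of $G$ whose distribution is proportional to $g^p$.
By the equality case of \eqref{eq:gibbs},
\begin{equation}\label{eq:g}
\log\norm g_{L^p(G)}^p=p\,\E\log g(\beta)+H(\beta)-\log\abs G.
\end{equation}

We expand $\beta$ into digits.
Put $Z_t:=\beta\bmod\Lambda_t$, so that $Z_0=\beta$, and $Z_t$ determines $Z_{t+1}$.
For each $0\le t<B$, choose a representative of every coset of $\Lambda_{t+1}$.
Let $\gamma_t\in\Lambda_{t+1}/\Lambda_0$ be the difference between $\beta$ and the representative of $Z_{t+1}$, and define the random polynomial
\begin{equation}
P_t:=\ell^{t+1}\partial_w\gamma_t\bmod\ell\ \in\F_\ell[v,w].
\end{equation}
Since $\ell>k$, the map $\gamma\mapsto\ell^{t+1}\partial_w\gamma\bmod\ell$ on $\Lambda_{t+1}$ has kernel $\Lambda_t$.
So $Z_{t+1}$ and $P_t$ together determine $Z_t$.

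Each $Q\in\calC$ is a point of $\F_\ell^2$, at which we can evaluate $P_t$.
For $1\le h\le B$, put
\begin{equation}\label{eq:E}
E_Q(h):=\sum_{t=0}^{h-1}H\bigl(P_t(Q)\mid Z_{t+1}\bigr),\qquad E(h):=\max_{Q\in\calC}E_Q(h).
\end{equation}
Note that $0\le E(h)\le h$.
For $Q=(X,Y)$ and $1\le t\le B$, we also put
\begin{equation}
\Sigma_{Q,t}:=\sum_{\theta\in\calP(Y,t-1)}T_{X,\theta}^2,\qquad\phi_Q(t):=\E\log\Sigma_{Q,t}(\beta).
\end{equation}
These expectations are finite, because $\Sigma_{Q,1}\ge g^2$ and $\Sigma_{Q,t}\le\ell\,\Sigma_{Q,t+1}$.

The first lemma says that constructive interference forces the digits of $\beta$ to have small entropy.

\begin{lemma}\label{lem:orth}
For $Q\in\calC$ and $1\le h\le B$, we have $E_Q(h)\le h+\phi_Q(h)-\phi_Q(1)$.
\end{lemma}

\begin{proof}
The term $t=0$ in \eqref{eq:E} is at most $1$.
It remains to show that, for $1\le t<B$,
\begin{equation}\label{eq:orth}
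H\bigl(P_t(Q)\mid Z_{t+1}\bigr)\le1+\phi_Q(t+1)-\phi_Q(t).
\end{equation}
Write $Q=(X,Y)$.
Fix a value of $Z_{t+1}$, with representative $\beta^*$.
Let $\gamma\in\Lambda_{t+1}$, and let $d:=\ell^{t+1}\partial_w\gamma(Q)\in\F_\ell$.
Consider a ball $\theta=w_0+\ell^t\Z_\ell\subset Y$.
For $v\in X$ and $w=w_0+\ell^ty\in\theta$, Taylor's formula gives
\[
\gamma(v,w)\equiv\gamma(v,w_0)+\ell^{-1}yd\pmod{\Z_\ell}.
\]
The terms of higher order are integral because $2t\ge t+1$.
The term $\gamma(v,w_0)$ lies in $\ell^{-B}W_0$, so it is constant modulo $\Z_\ell$ on each $M'\in\calP(X,B-1)$.
Let $\theta_y$, $y\in\F_\ell$, be the children of $\theta$.
We obtain $\Sigma_{Q,t+1}(\beta^*+\gamma)=\Sigma_{Q,t+1}(\beta^*)$ and
\[
\Sigma_{Q,t}(\beta^*+\gamma)=\sum_\theta\sum_{M'}\abs[\Big]{\sum_{y\in\F_\ell}\psi(\ell^{-1}yd)F_{M'\times\theta_y}(\beta^*)}^2=:\sigma(d).
\]
By Plancherel's theorem on $\F_\ell$, we have $\sum_d\sigma(d)=\ell\,\Sigma_{Q,t+1}(\beta^*)$.
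Now apply \eqref{eq:gibbs} to $\sigma$ and the conditional distribution of $P_t(Q)$.
Averaging over the values of $Z_{t+1}$ gives \eqref{eq:orth}.
\end{proof}

The second lemma says that digits of small entropy force $\beta$ to be sparse inside the cosets of $\Lambda(\theta)$.
It is the only place where transversality is used.

\begin{lemma}\label{lem:interp}
Let $1\le h\le h_1$, and let $Y$ be a child of $U$.
Let $\theta$ be a random element of $\calP(Y,h-1)$, which may depend on $\beta$, and put $\widetilde\beta:=\beta\bmod\Lambda(\theta)$.
Then
\begin{equation}\label{eq:interp}
H(\beta\mid\theta,\widetilde\beta)\le\sum_{m=1}^n\sum_{r=1}^{k_m}E(rh).
\end{equation}
\end{lemma}

\begin{proof}
After relabelling, we may assume that $Y_{m,i}\ne Y$ for all $m$ and all $1\le i\le k$.
Write $Q_{m,i}:=(X_m,Y_{m,i})$.
Let $0\le t<kh$ and $l:=\lfloor t/h\rfloor$.
We claim that $Z_t$ is determined by $\theta$, $\widetilde\beta$, $Z_{t+1}$, and the values
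\begin{equation}\label{eq:values}
P_t(Q_{m,i}),\qquad1\le m\le n,\quad1\le i\le k_m-l.
\end{equation}

Suppose that two outcomes $\beta,\beta'$ agree in all these data.
Their difference is represented by a polynomial
\[
\gamma=\sum_{j=0}^k(w-w_0)^j\gamma_j(v)\in\Lambda(\theta)\cap\Lambda_{t+1},
\]
where $w_0$ is the center of $\theta$.
For $1\le j\le l$, we have $\gamma_j\in\ell^{-jh}W_j\subset\ell^{-t}W_j$, so these terms do not contribute to $P_t-P_t'=\ell^{t+1}\partial_w\gamma\bmod\ell$.
For $j>l$, Lemma~\ref{lem:W} shows that $v^{m-1}$ can occur in $\ell^{t+1}\gamma_j\bmod\ell$ only if $m\le n_j$, that is, only if $j\le k_m$.
Since $k_m$ decreases with $m$, we may pass to a Newton basis in $v$ and write
\[
P_t-P_t'=(w-Y)^l\sum_{m=1}^n\Pi_m(w)\prod_{m'<m}(v-X_{m'}),\qquad\deg\Pi_m<k_m-l.
\]
Here $\Pi_m=0$ if $k_m\le l$.
Setting $v=X_1$ shows that $\Pi_1$ vanishes at the $k_1-l$ distinct points $Y_{1,i}\neq Y$, and so $\Pi_1=0$.
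Setting $v=X_2$ then gives $\Pi_2=0$, and so on.
Thus $P_t=P_t'$, which proves the claim.

Since $\Lambda(\theta)\subset\Lambda_{kh}$, the pair $(\theta,\widetilde\beta)$ determines $Z_{kh}$.
By the chain rule, the claim, and \eqref{eq:subadd},
\[
H(\beta\mid\theta,\widetilde\beta)=\sum_{t=0}^{kh-1}H(Z_t\mid Z_{t+1},\theta,\widetilde\beta)
\le\sum_{t=0}^{kh-1}\sum_{m=1}^n\ \sum_{1\le i\le k_m-\lfloor t/h\rfloor}H\bigl(P_t(Q_{m,i})\mid Z_{t+1}\bigr).
\]
A given pair $(m,i)$ occurs exactly for $t<(k_m-i+1)h$.
Its total contribution is $E_{Q_{m,i}}((k_m-i+1)h)$, and \eqref{eq:interp} follows with $r=k_m-i+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:slab}]
We first find $h\in[h_0,h_1]$ such that
\begin{equation}\label{eq:good}
E(rh)\le rE(h)+\epsilon rh\qquad\text{for all }1\le r\le k.
\end{equation}
Start with $h=h_0$, and replace $h$ by $rh$ whenever \eqref{eq:good} fails for some $r$.
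Each replacement increases the ratio $E(h)/h\in[0,1]$ by more than $\epsilon$.
So there are fewer than $1/\epsilon$ replacements, and $h$ never exceeds $h_1$.

Choose $Q=(X,Y)\in\calC$ with $E_Q(h)=E(h)$.
Given $\beta$, select $\theta\in\calP(Y,h-1)$ with probability $T_{X,\theta}(\beta)^2/\Sigma_{Q,h}(\beta)$, and put $\widetilde\beta:=\beta\bmod\Lambda(\theta)$.
By the equality case of \eqref{eq:gibbs},
\begin{equation}\label{eq:theta}
\E\log T_{X,\theta}(\beta)^2=\phi_Q(h)-H(\theta\mid\beta).
\end{equation}
By Lemma~\ref{lem:interp}, \eqref{eq:good}, and \eqref{eq:weight},
\begin{equation}\label{eq:sparse}
H(\beta\mid\theta,\widetilde\beta)\le\tfrac p2\bigl(E_Q(h)+\epsilon h\bigr).
\end{equation}

Condition on a value of $\theta$.
By \eqref{eq:loc-const}, the function $T_{X,\theta}$ is constant on cosets of $\Lambda(\theta)$, and by \eqref{eq:index} each coset has $\ell^{hp/2}$ elements in $G$.
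Apply \eqref{eq:gibbs} to $T_{X,\theta}^p$ and the conditional distribution of $\widetilde\beta$, and then average over $\theta$.
This gives
\begin{equation}\label{eq:norm-theta}
\E\log\norm{T_{X,\theta}}_{L^p(G)}^p\ge\tfrac p2\,\E\log T_{X,\theta}(\beta)^2+H(\widetilde\beta\mid\theta)+\tfrac p2h-\log\abs G.
\end{equation}
Let $I:=H(\theta)-H(\theta\mid\beta)=H(\beta)-H(\beta\mid\theta)\ge0$.
The chain rule gives
\begin{equation}\label{eq:chain}
H(\widetilde\beta\mid\theta)=H(\beta)-I-H(\beta\mid\theta,\widetilde\beta).
\end{equation}

Let $\Theta$ denote the sum over $\theta$ on the right-hand side of \eqref{eq:slab}.
We use \eqref{eq:gibbs} for the distribution of $\theta$, then \eqref{eq:theta}, \eqref{eq:norm-theta}, and \eqref{eq:chain}, and finally \eqref{eq:sparse} and $p\ge2$.
The result is
\begin{align*}
\tfrac p2\log\Theta
&\ge\tfrac p2H(\theta)+\E\log\norm{T_{X,\theta}}_{L^p(G)}^p\\
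&\ge\bigl(\tfrac p2-1\bigr)I+\tfrac p2\bigl(\phi_Q(h)+h\bigr)-H(\beta\mid\theta,\widetilde\beta)+H(\beta)-\log\abs G\\
&\ge\tfrac p2\bigl(\phi_Q(h)+h-E_Q(h)-\epsilon h\bigr)+H(\beta)-\log\abs G.
\end{align*}
By Lemma~\ref{lem:orth}, we have $\phi_Q(h)+h-E_Q(h)\ge\phi_Q(1)\ge2\,\E\log g(\beta)$.
In view of \eqref{eq:g}, we conclude that
\[
\tfrac p2\log\Theta\ge\log\norm g_{L^p(G)}^p-\tfrac p2\epsilon h,
\]
which is \eqref{eq:slab}.
\end{proof}

\begin{remark}
The square function is needed in Lemma~\ref{lem:orth}.
For the modulus of $F_{X\times\theta}$ itself, the term $\gamma(v,w_0)$ would oscillate with $v$, and the value at $\beta^*+\gamma$ would depend on more than the single digit $d$.
\end{remark}

\section{Lines on intersections of diagonal hypersurfaces}\label{sec:lines}

In this section we prove Theorem~\ref{thm:lines} by the circle method.
Besides Theorem~\ref{thm:mean}, we need the following inequality of Weyl type, which is the case $d=2$ of \cite[Theorem 1.3]{PPW13}.
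For $k\ge2$ there is $\sigma_0>0$ with the following property.
If $0<\sigma\le\sigma_0$, if $N$ is sufficiently large, and if
\[
\abs[\Big]{\sum_{1\le x,y\le N}e\Bigl(\sum_{1\le i+j\le k}\beta_{i,j}x^iy^j\Bigr)}\ge N^{2-\sigma/2},
\]
then there is an integer $1\le q\le N^{k\sigma}$ such that every $q\beta_{i,j}$ lies within $N^{k\sigma-i-j}$ of an integer.

\begin{proof}[Proof of Theorem~\ref{thm:lines}]
If $\mathbf x$ and $\mathbf y$ are linearly dependent, then all $(x_i,y_i)$ are multiples of one primitive vector.
The number of such pairs is $\lesssim\sum_{h\le N}h(N/h)^s\lesssim N^s\le N^{2s-p-1}$.
So we may count all solutions of \eqref{eq:lines}.
Their number is $\int_{[0,1]^R}f_1\dotsm f_s\,d\alpha$, where
\[
f_i(\alpha):=\sum_{z\in\Z^2\cap[-N,N]^2}e(\alpha\cdot\Phi_i(z)),\qquad
\Phi_i(x,y):=\bigl(c_{\kappa,i}x^{\kappa-j}y^j\bigr)_{\kappa,j}.
\]

Let $\frakM(Q)\subset\R^R/\Z^R$ be the union of the boxes
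\[
\abs{\alpha_{\kappa,j}-a_{\kappa,j}/q}\le QN^{-\kappa},\qquad q\le Q,\quad a\in(\Z/q\Z)^R,\quad\gcd(q,a)=1.
\]
Fix $0<\sigma\le\sigma_0$ with $4k(2R+3)\sigma\le1$, and put $Q:=N^{2k\sigma}$.
For large $N$, the boxes that make up $\frakM(2Q)$ are disjoint.

Apply the Weyl type inequality in each of the four quadrants, and multiply the resulting $q$ by $\prod_\kappa\abs{c_{\kappa,i}}$.
This shows that $\abs{f_i}\lesssim N^{2-\sigma/2}$ outside $\frakM(Q)$.
Multiplication of coordinates by non-zero integers preserves the measure on the torus, so Theorem~\ref{thm:mean} gives $\int\abs{f_i}^p\lesssim_\epsilon N^{p+\epsilon}$.
Since $s\ge p+1$, we obtain
\begin{equation}\label{eq:minor}
\int_{\frakM(Q)^c}\abs{f_1\dotsm f_s}\le\sum_i\int_{\frakM(Q)^c}\abs{f_i}^s\lesssim N^{2s-p-\sigma/4}.
\end{equation}

On $\frakM(2Q)$, write $\alpha_{\kappa,j}=a_{\kappa,j}/q+N^{-\kappa}\tau_{\kappa,j}$.
Splitting $z$ into residue classes modulo $q$ gives
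\begin{equation}\label{eq:major}
f_i(\alpha)=N^2G_i(q,a)I_i(\tau)+O(Q^2N),
\end{equation}
where
\[
G_i(q,a):=q^{-2}\sum_{z\bmod q}e\bigl(a\cdot\Phi_i(z)/q\bigr),\qquad I_i(\tau):=\int_{[-1,1]^2}e(\tau\cdot\Phi_i(z))\,dz.
\]
Put
\[
\frakS(Q):=\sum_{q\le Q}\ \sum_{\gcd(q,a)=1}\prod_iG_i(q,a),\qquad\frakJ(Q):=\int_{[-Q,Q]^R}\prod_iI_i(\tau)\,d\tau.
\]
The measure of $\frakM(2Q)$ is $O(Q^{2R+1}N^{-p})$, and $Q^{2R+3}\le N^{1/2}$.
Hence
\begin{equation}\label{eq:major-int}
\int_{\frakM(Q)}f_1\dotsm f_s=N^{2s-p}\bigl(\frakS(Q)\frakJ(Q)+O(N^{-1/2})\bigr).
\end{equation}

Define $\frakS^*$ and $\frakJ^*$ in the same way, with absolute values around the products.
By \eqref{eq:major}, the analogue of \eqref{eq:major-int} holds for $\abs{f_1\dotsm f_s}$, both on $\frakM(Q)$ and on $\frakM(2Q)$.
Subtracting and using \eqref{eq:minor}, we get
\[
\frakS^*(2Q)\frakJ^*(2Q)-\frakS^*(Q)\frakJ^*(Q)\lesssim N^{-\sigma/4}=Q^{-1/(8k)}.
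\]
This holds for all large $Q$, since $N$ is an arbitrary large real number.
Both $\frakS^*$ and $\frakJ^*$ are non-decreasing and are bounded below by a positive constant.
So the singular series $\frakS(\infty)$ and the singular integral $\frakJ(\infty)$ converge absolutely, with tails $O(Q^{-1/(8k)})$.
Together with \eqref{eq:minor} and \eqref{eq:major-int}, this proves \eqref{eq:asymptotic} with $C=\frakS(\infty)\frakJ(\infty)$ and $\eta=\sigma/4$.

Positivity follows in the usual way, see \cite{Sch85}.
The series $\frakS(\infty)$ is the absolutely convergent product of the local densities, and each of them is positive by Hensel's lemma if there is a non-singular local solution.
By Fourier inversion, $\frakJ(\infty)$ is the value at $0$ of the continuous density of the image of Lebesgue measure on $[-1,1]^{2s}$ under $\sum_i\Phi_i(z_i)$.
A non-singular real solution can be dilated into the open cube, and then the implicit function theorem shows that this value is positive.
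\end{proof}

\section{Lower bounds}\label{sec:lower}

Here we check that our results are sharp.

\begin{proposition}
If $q\ge2$ and all $c_z=1$, then the left-hand side of \eqref{eq:mean} is $\gtrsim N^q+N^{2q-p}$.
\end{proposition}

\begin{proof}
The square of the $L^2$ norm of the sum is at least its number of terms, so H\"older's inequality gives the first bound.
If $\abs{\alpha_{\kappa,j}}\le(10R)^{-1}N^{-\kappa}$ for all $\kappa$ and $j$, then the real part of the sum is $\gtrsim N^2$.
This set has measure $\gtrsim N^{-p}$, which gives the second bound.
\end{proof}

For Theorem~\ref{thm:lines}, let $s\ge4$ be even, and take $c_{\kappa,i}=1$ for $i\le s/2$ and $c_{\kappa,i}=-1$ for $i>s/2$.
Then \eqref{eq:lines} holds whenever $(x_i,y_i)=(x_{i+s/2},y_{i+s/2})$ for all $i\le s/2$.
This produces $\gtrsim N^s$ linearly independent pairs, which contradicts \eqref{eq:asymptotic} if $s<p$.

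Finally, the variable $\mu$ cannot be left unrefined in Theorem~\ref{thm:dec}.

\begin{example}\label{ex:strips}
Let $A=\{1\}\times\{1,\dots,\ell^a\}$ and $c_\xi=1$.
Then \eqref{eq:adic-system} is Vinogradov's system of degree $k$, and so
\[
\norm F_p^p\gtrsim\ell^{a(p-k(k+1)/2)}.
\]
On the other hand, $\bigl(\sum_{U\in\calP(a)}\norm{F_{\Z_\ell^\times\times U}}_p^2\bigr)^{p/2}=\ell^{ap/2}$.
The latter quantity is smaller by a power of $\ell^a$ as soon as $p>k(k+1)$, that is, as soon as $n\ge2$.
\end{example}

\appendix
\section{Facts about entropy}\label{sec:entropy}

All random variables take finitely many values, and $H(X):=-\sum_x\mathbb P(X=x)\log\mathbb P(X=x)$.

\subsection{The chain rule}
We have $H(X,Y\mid Z)=H(Y\mid Z)+H(X\mid Y,Z)$, and further conditioning never increases entropy.
Consequently, if $X$ is determined by $Y$, $Z$, and $X_1,\dots,X_r$, then
\begin{equation}\label{eq:subadd}
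H(X\mid Y,Z)\le\sum_{i=1}^rH(X_i\mid Z).
\end{equation}
A variable with at most $\ell$ values has entropy at most $\log\ell$.

\subsection{The Gibbs inequality}
Let $\sigma$ be a non-negative function on a finite set, and let $X$ take values in the support of $\sigma$.
Jensen's inequality, applied to $\sigma(x)/\mathbb P(X=x)$, gives
\begin{equation}\label{eq:gibbs}
\E\log\sigma(X)+H(X)\le\log\sum_x\sigma(x).
\end{equation}
Equality holds when the distribution of $X$ is proportional to $\sigma$.

\end{document}
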